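\documentclass[reqno, oneside]{amsart}
\usepackage{amssymb}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{rec}[thm]{Recollection}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{cnstr}[thm]{Construction}
\newtheorem{ntn}[thm]{Notation}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}

\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\Eb}{\overline{E}}
\newcommand{\eb}{\overline{e}}
\newcommand{\BPn}{BP\langle n\rangle}
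\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{Chromatic redshift for $\E_3$-ring spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show, at all primes and for all $n\geq 0$, that if an $\E_3$-ring spectrum has nontrivial $T(n)$-localization, then its algebraic $K$-theory has nontrivial $T(n+1)$-localization. This was previously known for $\E_\infty$-rings. The main step is to show that every such ring admits an $\E_1$-ring map to a Morava $K$-theory of height $n$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

At a fixed prime $p$, a spectrum can be studied one height at a time through its telescopic localizations $L_{T(n)}$, where $T(0)=\Q$. The redshift philosophy of Ausoni and Rognes \cite{AR} predicts that algebraic $K$-theory turns information at height $n$ into information at height $n+1$.

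One half of this prediction needs no commutativity. It follows from the purity theorem of Land-Mathew-Meier-Tamme and Clausen-Mathew-Naumann-Noel:

\begin{thm}[\cite{LMMT, CMNN}]\label{thm:purity}
Let $n\geq 1$ and let $A\to B$ be a $T(n-1)\oplus T(n)$-equivalence of $\E_1$-rings, assumed $p$-local if $n=1$. Then $K(A)\to K(B)$ is a $T(n)$-equivalence.
\end{thm}

The other half asks for the new height to actually appear. Yuan \cite{Yuan} proved that it does for Lubin-Tate theories, for Tate constructions on $\E_\infty$-rings, and for the iterated $K$-theory of fields. Burklund, Schlank and Yuan then showed that every nonzero $T(n)$-local $\E_\infty$-ring maps to a Lubin-Tate theory, and deduced:

\begin{thm}[\cite{BSY}]\label{thm:BSY}
Let $n \geq 0$ and let $R$ be an $\E_\infty$-ring with $L_{T(n)}R\neq 0$. Then $L_{T(n+1)}K(R)\neq 0$.
\end{thm}

The statement is false for $\E_1$-rings, whose $K$-theory can vanish altogether. Ramzi \cite{Ramzi} has shown that it is also false for rigid symmetric monoidal categories. The case of $\E_m$-rings with $2\leq m<\infty$ has remained open (see the introductions of \cite{Ramzi, Zha}). In this paper, we settle it for all $m\geq 3$:

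\begin{thmx}\label{thm:A}
Let $n\geq 0$ and let $R$ be an $\E_3$-ring with $L_{T(n)}R\neq 0$. Then $L_{T(n+1)}K(R)\neq 0$.
\end{thmx}

We also obtain a converse to purity: for a $p$-local $\E_3$-ring $R$ and $n\geq 1$, the spectrum $K(R)$ is $T(n)$-acyclic \emph{if and only if} $R$ is $T(n-1)\oplus T(n)$-acyclic (Corollary \ref{cor:support}).

Theorem \ref{thm:A} cannot be proved by mapping to an $\E_\infty$-ring. Burklund \cite{Burklund} constructs $\E_3$-rings of every height $n\geq 1$ in which $p$ is nilpotent, whereas an $\E_\infty$-ring in which $p$ is nilpotent is $T(n)$-acyclic \cite{MNN}. We map to a Morava $K$-theory instead.

\begin{ntn}\label{ntn:E}
For $n\geq 1$ and $k$ an algebraically closed field of characteristic $p$, let $E=E(k)$ be the Lubin-Tate theory of the Honda formal group of height $n$ over $k$. Choose a unit $u\in\pi_2E$ and a complex orientation. Put $u_0=p$ and $u_i=u^{1-p^i}v_i$, so that $u_0,\dots,u_{n-1}$ generate the maximal ideal of $\pi_0E$. Each $E/u_i$ admits an $\E_1$-$E$-algebra structure \cite{Angeltveit}, and we set
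\[
\Eb=\Eb(k)=E/u_0\otimes_E\cdots\otimes_E E/u_{n-1},\qquad \pi_*\Eb=k[u^{\pm1}].
\]
All choices are made over $k_0=\overline{\F}_p$ and extended to $k$. We write $e$ and $\eb$ for the connective covers of $E$ and $\Eb$. For $n=0$, we take $k_0=\overline{\Q}$ and $E(k)=\Eb(k)=k[u^{\pm 1}]$.
\end{ntn}

\begin{thmx}\label{thm:B}
Let $n\geq 0$ and let $R$ be an $\E_3$-ring with $L_{T(n)}R\neq 0$. Then there are an algebraically closed field $k\supset k_0$ and a map of $\E_1$-rings $R\to\Eb(k)$.
\end{thmx}

Outside the $\E_\infty$ setting, redshift has been known in particular families. Hahn and Wilson \cite{HW} proved it for $\E_3$-$BP$-algebra forms of $\BPn$, Angelini-Knoll, Hahn and Wilson \cite{AKHW} for Morava $K$-theories, and Angelini-Knoll \cite{AK} for $\E_1$-$MU$-algebra forms of $\BPn$; see also \cite{ABM}. These works prove Lichtenbaum-Quillen statements as well, which we do not address. For $n\geq 1$, our proof does not use Theorem \ref{thm:BSY}, but it does use the main theorem of \cite{HW}. We do not know whether Theorem \ref{thm:A} holds for $\E_2$-rings.

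\begin{rmk}
We use without comment that a ring spectrum is $T(n)$-acyclic if and only if it is $K(n)$-acyclic \cite[Lemma 2.3]{LMMT}. We also use that $K$ and $\THH$ take $\E_m$-rings to $\E_{m-1}$-rings, compatibly with the trace \cite{BGT}.
\end{rmk}

\subsection{Outline of methods}

The ring $\Eb$ is not an algebra over $R$, so knowing that $K(\Eb)$ has height $n+1$ is not enough to deduce Theorem \ref{thm:A} from Theorem \ref{thm:B}. We use the following criterion, in which $\BPn$ denotes one of the $\E_3$-rings of \cite{HW}.

\begin{thmx}\label{thm:C}
Let $n\geq 1$ and let $R$ be an $\E_2$-ring. Suppose that $R$ receives an $\E_2$-map from $\BPn^\wedge_p$, that the unit of $R$ factors through a connective finite spectrum of type $n$, and that $R$ admits an $\E_1$-map to some $\Eb(k)$. Then $L_{T(n+1)}K(R)$ and $L_{T(n)}K(R)$ are nonzero.
\end{thmx}

As in \cite{Yuan}, the proof plays Kuhn's blueshift theorem against the Tate orbit lemma. If $K(R)$ were $T(n+1)$-acyclic, then a high iterate of the Tate construction on $\THH(\tau_{\geq 0}R)$ would be $T(n)$-acyclic (Section \ref{sec:tate}). But every iterate of the Tate construction on $\THH(\eb)$ sees the powers of $v_n$ (Section \ref{sec:C}).

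The proof of Theorem \ref{thm:B} occupies Sections \ref{sec:nilp} and \ref{sec:residue} and has the following steps:
\begin{enumerate}
\item We form the free $\E_1$-$R$-algebra $W$ which kills a maximal family of maps from compact $R$-modules to $R$. This is an algebra version of Balmer's homological residue fields \cite{Balmer}. For residue fields and related questions in the rational $\E_\infty$ setting, see \cite{Mathew, Hyslop}.
\item Because $W$ has a bimodule resolution of length one, the ``Toda brackets'' of $R$ that become defined in $W$ lift to the $\E_2$-center of $W$. This uses the braiding on $R$-modules, and hence the $\E_3$-structure.
\item An argument of Devinatz-Hopkins-Smith \cite{DHS} shows that non-invertible central classes can be killed. By maximality, $W$ behaves like a field on compact $R$-modules.
\item An argument of Hopkins-Mahowald shows that $u_0,\dots,u_{n-1}$ remain independent in this field. This lets us build an $R$-$\Eb$-bimodule of rank one over $\Eb$.
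\end{enumerate}
We assemble the results in Section \ref{sec:redshift}.

\section{Iterated Tate constructions}\label{sec:tate}

In this section $n\geq 1$, and all group actions are Borel. We fix a finite spectrum $V$ of type $n$ and a $v_n$-self map $v$ of $V$. We need the following two results.

\begin{thm}[Kuhn \cite{Kuhn}]\label{thm:Kuhn}
If $X$ is a $T(n)$-local spectrum with $C_p$-action, then $L_{T(n)}X^{tC_p}=0$.
\end{thm}

\begin{thm}[Tate orbit lemma, {\cite[Lemma I.2.1]{NS}}]\label{thm:orbit}
If $X$ is a bounded below spectrum with $C_{p^2}$-action, then $(X_{hC_p})^{t(C_{p^2}/C_p)}=0$.
\end{thm}

\subsection{The Frobenius tower}

For $j\geq1$, let $\lambda_j$ be the character $z\mapsto z^{p^{j-1}}$ of $S^1$, and let $a\colon S^0\to S^{\lambda_j}$ be the inclusion. For a spectrum $X$ with $S^1$-action, put
\begin{equation}\label{eq:Phi}
\Phi_jX=(X^{hC_{p^{j-1}}})^{tC_p}\simeq\colim_c\,(X\otimes S^{c\lambda_j})^{hC_{p^j}}.
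\end{equation}
Thus $\Phi_1X=X^{tC_p}$. Identifying $S^1/C_p$ with $S^1$, we have $\Phi_{j+1}X=\Phi_j(X^{hC_p})$.

\begin{cnstr}
If $X$ is bounded below, then $\Phi_j(X_{hC_p})=0$ for all $j$. For $j=1$ this is Theorem \ref{thm:orbit}. That case gives $(X_{hC_p})^{hC_p}\simeq (X_{hC_p})_{hC_p}$, and the general case follows by induction. Hence $\Phi_{j+1}X\simeq\Phi_j(X^{tC_p})$. A bounded below cyclotomic spectrum $X$, with Frobenius $\varphi\colon X\to X^{tC_p}$, therefore has a natural tower
\[
X\xrightarrow{\varphi}\Phi_1X\to\Phi_2X\to\cdots,
\]
in which the fiber of $\Phi_jX\to\Phi_{j+1}X$ is $\Phi_j(\fib\varphi)$.
\end{cnstr}

\begin{lem}\label{lem:stable}
If $V/v\otimes\fib\varphi$ is bounded above, then $\Phi_1X\to\Phi_jX$ is a $T(n)$-equivalence for all $j$.
\end{lem}
\begin{proof}
Let $C=\fib\varphi$. It suffices to show that $\Phi_j(V\otimes C)$ is $T(n)$-acyclic for all $j$. The cofiber of $V\otimes C\to V[v^{-1}]\otimes C$ is filtered by desuspensions of $V/v\otimes C$, so it is bounded above. By \eqref{eq:Phi}, $\Phi_j$ takes it to a filtered colimit of bounded above spectra, which is $T(n)$-acyclic. The spectrum $V[v^{-1}]\otimes C$ and its homotopy fixed points are $T(n)$-local, so $\Phi_j(V[v^{-1}]\otimes C)$ is $T(n)$-acyclic by Theorem \ref{thm:Kuhn}.
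\end{proof}

\subsection{Blueshift for the higher stages}

\begin{prop}\label{prop:vanish}
Let $X$ be an $\E_1$-ring with $S^1$-action, and let $A\to X^{hS^1}$ be a map of $\E_1$-rings. Suppose that $\pi_*(V''\otimes A)$ is finite for every finite spectrum $V''$ of type $n+2$. If $L_{T(n+1)}X^{hS^1}=0$, then $L_{T(n)}\Phi_jX=0$ for $j\gg0$.
\end{prop}
\begin{proof}
We show that $v$ and $a$ are each essentially divisible by the other.

\emph{Step 1.} Work with $C_p$-spectra, and let $\lambda$ be the standard character. The spectrum $(V^\vee\otimes V[v^{-1}])^{tC_p}$ has the form $V\otimes Y$ with $v$ acting invertibly. So it is $T(n)$-local, and it vanishes by Theorem \ref{thm:Kuhn}. Hence $a^c\colon V\to V[v^{-1}]\otimes S^{c\lambda}$ is equivariantly null for some $c$. Since $V\otimes S((c+2)\lambda)_+$ is compact, we may replace $v$ by a power and assume that $a^cv$ vanishes on it. We obtain a factorization
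\begin{equation}\label{eq:vdiv}
a^cv=z\circ a^{c+2}\colon\ \Sigma^{|v|}V\to\Sigma^{|v|}V\otimes S^{(c+2)\lambda}\to V\otimes S^{c\lambda}.
\end{equation}

\emph{Step 2.} Let $V'=V/v$, and let $w$ be a $v_{n+1}$-self map of $V'$. By hypothesis, the unit map $V'\to V'\otimes X^{hS^1}$ extends over $V''=V'/w^N$ for some $N$. By $A$-linearity, it then factors through $V''\otimes A$. So the equivariant map $V'\to V'\otimes X$ factors through $V''\otimes A$ with trivial action.

The spectrum $V''\otimes A$ has a finite filtration, of length $\ell$ say, by shifts of $\F_p$. The map $a\colon S^0\to S^{\lambda_j}$ factors through $S^{\lambda_1}\to S^{\lambda_2}\to\cdots\to S^{\lambda_j}$. Each of these maps has degree $p$, so it is equivariantly null after tensoring with $\F_p$. Thus for $j>\ell$, the map $a$ is null on $V''\otimes A$. It follows that $V'\to V'\otimes X\otimes S^{\lambda_j}$ is null. By $X$-linearity, $a$ is null on $V'\otimes X$.

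\emph{Step 3.} Let $j>\ell$, let $Y=V\otimes X$, and restrict to $C_{p^j}$. Here $\lambda_j$ is pulled back from the quotient $C_p$, so \eqref{eq:vdiv} applies to it. By Step 2, the map $a$ on $\Sigma^{|v|}Y$ factors as $z'\circ v$ for some $z'\colon Y\to\Sigma^{|v|}Y\otimes S^{\lambda_j}$. Since $a$ is natural, we get
\[
a^cv=z\circ a^{c+1}\circ z'\circ v=(z\circ z'\circ a)\circ a^cv .
\]
The endomorphism $z\circ z'\circ a$ of $Y\otimes S^{c\lambda_j}$ is nonequivariantly null, because $a$ is. So $1-z\circ z'\circ a$ is an equivalence, and $a^cv=0$ on $Y$. By \eqref{eq:Phi}, $V[v^{-1}]\otimes\Phi_jX=0$.
\end{proof}

\section{Proof of Theorem \ref{thm:C}}\label{sec:C}

We continue to assume $n\geq1$. We need two properties of the Frobenius on $\THH(\eb)$.

\begin{rec}[{\cite[\S IV.4]{NS}, \cite[\S 6.1]{BMS}}]\label{rec:bok}
We have $\pi_*\THH(k)=k[\mu]$ with $|\mu|=2$, and the Frobenius identifies $\pi_*\THH(k)^{tC_p}$ with $k[\mu^{\pm1}]$. The class $\mu$ lifts to $\pi_2\THH(k)^{hS^1}$, where $t\mu=p$ for a complex orientation $t$. For any $\THH(k)$-module $M$ with compatible $S^1$-action, $M^{tC_p}\simeq M^{tS^1}/p$.
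\end{rec}

The first property is a form of the Segal conjecture. We prove it by the method of \cite[\S4]{HW}; compare also \cite{AKHW}.

\begin{prop}\label{prop:segal}
Let $C$ be the fiber of $\varphi\colon\THH(\eb)\to\THH(\eb)^{tC_p}$. Then $V'\otimes C$ is bounded above for every finite spectrum $V'$ of type $n+1$.
\end{prop}
\begin{proof}
The spectrum $C$ is an $e$-module, and $u$ acts nilpotently on the compact $e$-module $V'\otimes e$. So it suffices to show that $C/u$ is bounded above.

Filter $e$ and $\eb$ by $\tau_{\geq 2*}$. This gives a filtration $X^*$ on $X=\THH(\eb)$, together with a filtered Frobenius $X^w\to (X^{pw})^{tC_p}$ \cite[Appendix A]{AMMN}. Both sides are complete, because $X^w$ is $2w$-connective. The weight $w$ part of $\gr\eb$ lies in degree $2w$, so $\gr\eb$ is determined by its homotopy ring. It is therefore the commutative $\gr e$-algebra $k[u]$. As an $\E_1$-ring, it is the tensor product of $k$ with the free $\E_1$-ring on $u$. Thus $\pi_*\gr X=k[\mu,u]\otimes\Lambda(du)$, and
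\[
\gr^wX=\THH(k)\otimes Y_w,\qquad Y_0=S^0,\quad Y_w=S^1_+\wedge_{C_w}(S^2)^{\wedge w}\ \text{ for } w\geq 1.
\]

The finite $C_p$-space $Y_w$ is free away from the basepoint if $p\nmid w$. The fixed points of $Y_{pw}$ are $Y_w$, and their inclusion induces the Frobenius. So the associated graded of $\varphi$ is $\THH(k)\otimes Y_w\to\THH(k)^{tC_p}\otimes Y_w$, which on homotopy groups inverts $\mu$. Hence $\pi_*\gr C$ is a free $k[u]$-module whose generators lie in weights $0$ and $1$ and in degrees that are bounded above. By completeness, $C/u$ is bounded above.
\end{proof}

\begin{prop}\label{prop:inj}
The composite $\eb\to\THH(\eb)\to\THH(\eb)^{tC_p}$ is injective on homotopy groups.
\end{prop}
\begin{proof}
The composite is $e$-linear, so it suffices to show that no power of a generator $u\in\pi_2e$ maps to zero.

\emph{Step 1.} Let $B=\bigoplus_{w\geq0}\Sigma^{2w}MU$ be the graded $\E_\infty$-ring given by the Thom spectrum of $\mathbb{N}\times BU\subset\Z\times BU$. Write $\pi_*B=MU_*[y]$. There is an $\E_2$-map $B\to e$ sending $y$ to a generator of $\pi_2e$, which we take to be $u$. Indeed, by \cite{AB} it suffices to show that the $\E_2$-map $\Z\times BU\to\mathrm{Pic}(E)$ is null, and we argue as in \cite{CM}. Its double delooping is a map $BU\to B^2\mathrm{Pic}(E)$. This is null on the bottom cell because $\Sigma^2E\simeq E$. The remaining cells are even, and the higher even homotopy groups of the target vanish.

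So $\eb$ is an $\E_1$-$B$-algebra. Let $T=\THH(\eb/B)$. Base change along the projection $B\to MU$ gives an equivariant equivalence $T/y\simeq T_0:=\THH(k/MU)$.

\emph{Step 2.} We claim that $T_0^{tC_p}$ is even and has nonzero unit. The unit is nonzero because of the ring map to $k^{tC_p}$. The ring $\pi_*(k\otimes_{MU}\THH(MU))\cong H_*(SU;k)$ is exterior on odd classes, so $T_0/\mu\simeq k\otimes_{\THH(MU)}MU$ is even. As $T_0$ is connective, it follows that $T_0$ is even and that $\mu$ acts injectively on $\pi_*T_0$. The Tate spectral sequence collapses, and $p=t\mu$ acts injectively on the even ring $\pi_*T_0^{tS^1}$. The claim follows from Recollection \ref{rec:bok}.

Since $T^{tC_p}/y\simeq T_0^{tC_p}$, multiplication by $y$ is injective on the even homotopy groups of $T^{tC_p}$. Hence $y^N\cdot1\neq0$ in $\pi_*T^{tC_p}$ for all $N$.

\emph{Step 3.} By naturality of the Tate diagonal, the image of $u^N$ in $\pi_*T^{tC_p}$ is $\varphi_B(y)^N\cdot 1$, where $\varphi_B\colon B\to B^{tC_p}$ is the Tate-valued Frobenius. Multiplication gives a $C_p$-equivariant equivalence from $MU\otimes(S^2)^{\otimes p}$ to the weight $p$ summand of $B$. The class $\varphi_B(y)$ is induced by the diagonal $S^2\to(S^2)^{\wedge p}$, whose cofiber is a finite free $C_p$-complex. So $\varphi_B(y)$ generates the Tate construction of this summand as an $MU^{tC_p}$-module; that is, it is a unit multiple of $y^p$. Step 2 now finishes the proof.
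\end{proof}

The last input is the Lichtenbaum-Quillen theorem of Hahn and Wilson:

\begin{thm}[{\cite[Theorems A and B]{HW}}]\label{thm:HW}
There is an $\E_3$-ring form of $\BPn$ such that $\pi_*(V''\otimes K(\BPn^\wedge_p))$ is finite for every finite spectrum $V''$ of type $n+2$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Let $r=\tau_{\geq0}R$. The given maps lift to an $\E_2$-map $\BPn^\wedge_p\to r$, a factorization $\Sph\to V\to r$ of the unit with $V$ of type $n$, and an $\E_1$-map $r\to\eb$. Write $X=\THH(\eb)$, and consider
\[
g\colon V\to r\to\THH(r)\to X\to\Phi_1X .
\]

We claim that $g$ is nonzero after $T(n)$-localization. Choose $v$ to act on $K(n)_*V$ by a power of $v_n$ \cite[Theorem 9]{HS}. If the claim fails, then $g\circ v^m=0$ for some $m$. By Proposition \ref{prop:inj}, the composite
\[
\Sph^{m|v|}\to\Sigma^{m|v|}V\xrightarrow{v^m}V\to\Eb
\]
is then null. But $\Eb$ is a sum of shifts of $K(n)$, so this composite is a power of $v_n$ times the unit of $\Eb$. This proves the claim.

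In particular, $\THH(r)$ is not $T(n)$-acyclic. Since $r\to R$ is a $T(n)$-equivalence, neither is $\THH(R)$. The ring map $K(R)\to\THH(R)$ then shows that $L_{T(n)}K(R)\neq0$.

Now suppose that $L_{T(n+1)}K(R)=0$. By Theorem \ref{thm:purity}, $L_{T(n+1)}K(r)=0$. We have ring maps
\[
K(\BPn^\wedge_p)\to K(r)\to\THH(r)^{hS^1},
\]
so Theorem \ref{thm:HW} and Proposition \ref{prop:vanish} give $L_{T(n)}\Phi_j\THH(r)=0$ for some $j$. The composite of $g$ with $\Phi_1X\to\Phi_jX$ factors through $\Phi_j\THH(r)$. But $\Phi_1X\to\Phi_jX$ is a $T(n)$-equivalence, by Lemma \ref{lem:stable} and Proposition \ref{prop:segal}. This contradicts the claim.
\end{proof}

\section{Nilpotence in $\E_2$-rings}\label{sec:nilp}

This section adapts two classical arguments. Everything is $p$-local, and homology has $\F_p$ coefficients unless stated otherwise.

\subsection{Killing central classes}

The endomorphisms of the unit of a monoidal stable $\infty$-category form an $\E_2$-ring, which acts naturally on the objects of any module category.

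\begin{prop}\label{prop:kill}
Let $\cB$ be a presentably monoidal stable $\infty$-category, and let $\cD$ be a presentable left $\cB$-module in which $K(n)\otimes Y\neq0$ for every $Y\neq 0$. Let $Y\in\cD$ be compact and nonzero, and let $x\in\pi_d\End(\one_{\cB})$ with $d\in\{0,1\}$. If $d=0$, assume that $x$ does not act invertibly on $Y$. Then $x$ acts as zero on some nonzero object of $\cD$.
\end{prop}

Let $F$ be the free $\E_2$-ring on a class of degree $1$. We grade it by weight, and augment it to $\Sph$. We write $M(a)$ for a graded module $M$ with its weights raised by $a$. The \emph{codegree} of a class of weight $w$ and degree $d$ is $2w-d$.

\begin{rec}\label{rec:F}
We have $F\simeq\Sigma^\infty_+\Omega^2S^3$. The bar construction $\Sph\otimes_F\Sph\simeq\Sigma^\infty_+\Omega S^3$ is $\bigoplus_{w\geq0}\Sigma^{2w}\Sph(w)$. Its integral homology is polynomial on a primitive class $z$. By \cite{CLM},
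\[
H_*F=\Lambda(x_0,x_1,\dots)\otimes\F_p[y_1,y_2,\dots],
\]
where $x_i$ and $y_i$ have weight $p^i$ and codegrees $1$ and $2$ respectively. For $p=2$ this description is additive, and $y_{i+1}=x_i^2$. The Milnor primitive $Q_n$ is a derivation. It kills each $y_i$ and each $x_i$ with $i\leq n$, and $Q_nx_i=\pm y_{i-n}^{p^n}$ for $i>n$ (see \cite{Yamaguchi, Ravenel}).
\end{rec}

A graded $F$-module has a functorial filtration by the weights of its cells. For the module $\Sph$, let $J[a,b)$ be the subquotient with one cell $\Sigma^{2w}F(w)$ for each $a\leq w<b$. Thus $J[0,1)=F$ and $\colim_bJ[0,b)=\Sph$. Let $\iota_m\colon I_m\to F$ be the fiber of $F\to J[0,m+1)$. The cells of $I_m$ have weights $1,\dots,m$ and codegree $1$.

\begin{lem}\label{lem:DHS}
For each $m$ there is an $r$ such that the $F$-module map $\iota_m^{\otimes r}\colon I_m^{\otimes_F r}\to F\to K(n)\otimes F$ is null.
\end{lem}

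The modules $G_j$ and the self maps $b$ in the proof are those of \cite{DHS}.

\begin{proof}
If $n=0$, then $\Q\otimes F$ lies in weights $0$ and $1$, and $r=2$ works. Let $n\geq1$. For $q=p^j$, put $G_j=J[0,q)$. Thick subcategories will be closed under shifts of weight.

\emph{Step 1: homology.} The cobar spectral sequence computing $H_*G_j$ starts from the $\F_p[z]$-comodule spanned by the $z^w$ with $w<q$. It collapses, because cobar degree equals codegree. As a coalgebra, $\F_p[z]$ is the tensor product of this span with $\F_p[z^q]$. Therefore $F\to G_j$ induces
\[
H_*G_j\cong H_*F/(x_0,\dots,x_{j-1},y_1,\dots,y_j).
\]
In particular, classes of weight $w$ in $H_*G_j$ have codegree at most $w/q$. The $Q_n$-Margolis homology of $G_j$ is
\[
\Lambda(x_j,\dots,x_{j+n})\otimes\bigotimes_{i>j}\F_p[y_i]/(y_i^{p^n}).
\]
Its classes of weight $w$ have codegree at most $C+2w/(p^2q)$, where $C=n+1+2p^n$.

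\emph{Step 2: a self map.} The projection $\Sph\otimes_F\Sph\to\Sigma^{2a}\Sph(a)$ is adjoint to an $F$-module map $\Sph\to\Sigma^{2a}\Sph(a)$. On cells, this map is $z^w\mapsto\binom{w}{a}z^{w-a}$. If $a=q$ or $a=(p-1)q$, then $\binom wa$ is prime to $p$ for $a\leq w<pq$. For these $a$, we obtain equivalences $J[a,pq)\simeq\Sigma^{2a}J[0,pq-a)(a)$. Under them, the boundary maps
\[
J[(p-1)q,pq)\to\Sigma J[0,(p-1)q)\quad\text{and}\quad J[q,pq)\to\Sigma J[0,q)
\]
compose to a map $b\colon\Sigma^{2pq-2}G_j(pq)\to G_j$. The cofiber of each boundary map is a shift of $G_{j+1}$. So $\cof(b)$ lies in the thick subcategory generated by $G_{j+1}$.

\emph{Step 3: $K(n)\otimes b$ is nilpotent.} The map $b$ raises weight by $pq$ and codegree by $2$. Over the same range of weights, the bound on Margolis homology in Step 1 grows by only $2/p$. So for $\alpha\in k(n)_*G_j$ and $s\gg0$, the class $b^s\alpha$ lies in a degree below all the Margolis homology of its weight. Each weight of $G_j$ is a finite spectrum, and a generator of a free $\F_p[v_n]$-summand of its $k(n)$-homology gives a nonzero class in Margolis homology. Hence $b^s\alpha$ is $v_n$-power torsion, and $K(n)\otimes G_j[b^{-1}]=0$. Since $G_j$ is compact, $K(n)\otimes b^s=0$ for some $s$.

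It follows that $K(n)\otimes G_j$ is a retract of $K(n)\otimes\cof(b^s)$. By Step 2 and induction, $K(n)\otimes F$ lies in the thick subcategory generated by $K(n)\otimes G_j$, for every $j$.

\emph{Step 4.} Take $q\geq2m$. The cells of $I_m^{\otimes3}\otimes_FG_j$ have codegree $3$ and weight less than $3q$. By Step 1 and the Hurewicz theorem, $G_j$ has no homotopy in these bidegrees. So $\iota_m^{\otimes3}\otimes G_j=0$. The modules $M$ such that $\iota_m^{\otimes r}\otimes M=0$ for some $r$ form a thick subcategory. It contains $K(n)\otimes G_j$, and hence $K(n)\otimes F$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:kill}]
Write $Z=\End(\one_\cB)$. A class $x_1\in\pi_1Z$ gives an $\E_2$-map $F\to Z$, and so a monoidal functor from $F$-modules to $\cB$. Let $S\in\cB$ be the image of $\Sph$. It is an algebra in which $x_1$ vanishes, so $x_1\otimes S=0$.

We claim that $Y'\to S\otimes Y'$ is not null for any nonzero compact $Y'\in\cD$. Otherwise, by compactness, $\iota_m\otimes Y'$ has a section for some $m$. Then so does $\iota_m^{\otimes r}\otimes Y'$ for every $r$. By Lemma \ref{lem:DHS}, the map $Y'\to K(n)\otimes Y'$ is null, so $K(n)\otimes Y'=0$, a contradiction.

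If $d=1$, we take $x_1=x$, and $S\otimes Y$ is the required object.

Let $d=0$, and form the cofiber sequence $\one\xrightarrow{x}\one\xrightarrow{i}M\xrightarrow{\partial}\Sigma\one$. Then $x\otimes M=i\circ x_1\circ\partial$ for some $x_1\in\pi_1Z$. It suffices to check this over the graded free $\E_2$-ring on $x$. There, $x\otimes M$ vanishes on the bottom cell, so it equals $h\circ\partial$ for some $h\in\pi_1M$. The class $\partial h$ is a scalar multiple of $x$, for weight reasons, and it is killed by $x$. Since $x^2$ is not torsion, $\partial h=0$, so $h$ lifts along $i$.

Form $S$ using this $x_1$. Then $x$ acts as zero on $M\otimes S\otimes Y$. If this object were zero, then $x$ would act invertibly on $S\otimes Y$. By naturality of the action, $\map(Y/x,S\otimes Y)$ would vanish, and hence so would $\map(Y/x,S\otimes(Y/x))$. This contradicts the claim for $Y'=Y/x$.
\end{proof}

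\subsection{Regular parameters}

The next lemma is a variant of the Hopkins-Mahowald theorem, with the same proof (cf.\ \cite[\S4]{MNN}). We write $[c]$ for the Teichm\"uller lift of $c\in k$.

\begin{lem}\label{lem:HM}
Let $n\geq1$, and let $f=\sum_{i<n}[c_i]u_i$ with $c_i\in k$ not all zero. If $E\to Z$ is a map of $\E_2$-rings sending $f$ to zero, then $K(n)\otimes Z=0$.
\end{lem}
\begin{proof}
Let $j$ be maximal with $c_j\neq0$. Put
\[
f'=u^{p^j-1}f=\sum_{i\leq j}a_iv_i,\qquad a_i=[c_i]u^{p^j-p^i}\in\pi_*e.
\]
Let $Z_0$ be obtained from $e$ by attaching an $\E_2$-cell along $f'$. It is connective, it has $\E_2$-maps to $Z$ and to $k$, and $H_0Z_0$ is a local ring with residue field $k$. It suffices to show that $K(n)\otimes Z_0=0$.

Let $\overline H=\cof(\Sph\to\F_p)$. The class $v_i$ is the boundary of a class $z_i\in\pi_{2p^i-1}(\overline H\otimes BP)$. The image of $z_i$ in the dual Steenrod algebra is a unit multiple of $\tau_i$ modulo decomposables (for $p=2$, read $\xi_{i+1}$). The boundary of $\sum a_iz_i$ is $f'$, which vanishes in $Z_0$. So this sum lifts to a class in $H_{2p^j-1}Z_0$. Since $a_i\mapsto0$ in $\pi_*k$ for $i<j$, the image of the lift in $H_*k$ is a unit multiple of $\tau_j$ modulo decomposables.

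The top Dyer-Lashof operation of an $\E_2$-ring carries $\tau_i$ to $\pm\tau_{i+1}$ modulo decomposables, by Steinberger's calculation \cite[Chapter III]{BMMS} and the Cartan formula. Applying it $n-j$ times, we get a class $x\in H_{2p^n-1}Z_0$ which maps to a unit multiple of $\tau_n$ modulo decomposables. Then $Q_nx\in H_0Z_0$ is a unit. As $Q_n$ is a derivation, the Margolis homology of $Z_0$ vanishes. Since $Z_0$ is connective, $K(n)_*Z_0=0$.
\end{proof}

\section{Residue fields}\label{sec:residue}

Theorem \ref{thm:B} will follow from this special case:

\begin{thm}\label{thm:point}
Let $R$ be a nonzero $\E_3$-algebra in $E(k_0)$-modules, and suppose that $u_0,\dots,u_{n-1}$ are nilpotent in $\pi_0R$. Then there is an $\E_1$-map $R\to\Eb(k)$ for some algebraically closed field $k\supset k_0$.
\end{thm}

For $k\supset k_0$, let $R_k=R\otimes_{E(k_0)}E(k)$, and let $\cC$ be the $\infty$-category of $R_k$-modules. It is $\E_2$-monoidal, with unit $\one=R_k$. Its compact objects are the retracts of finite cell modules, and they are dualizable. If $X\in\cC$ is nonzero, then $X\otimes_E\Eb\neq0$ because the $u_i$ are nilpotent. Hence $K(n)\otimes X\neq0$.

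\subsection{Free quotients and their centers}

\begin{cnstr}
Let $\cJ$ be a set of maps from compact objects to $\one$, and let $D\to\one$ be their sum. Let $W=W_\cJ$ be the universal $\E_1$-algebra in $\cC$ with a nullhomotopy of $D\to\one\to W$. We write $\eta$ for its unit. We call $\cJ$ \emph{consistent} if $W\neq0$, or equivalently if all maps in $\cJ$ vanish in some nonzero algebra. A filtered colimit of nonzero algebras is nonzero. So every consistent set lies in a maximal one.
\end{cnstr}

Fix a consistent $\cJ$. A map $X\to Y$ is \emph{$W$-null} if $X\to Y\to W\otimes Y$ is null. It is \emph{$W$-epi} if $Y\to\cof$ is $W$-null, and \emph{$W$-mono} if $\fib\to X$ is $W$-null. In these two cases it becomes a split epimorphism or monomorphism of $W$-modules.

A $W$-null map induces zero on maps into any left $W$-module, and a $W$-epi induces an injection. By the braiding, $W$-null maps form a two-sided tensor ideal. So a map of compact objects is $W$-null if and only if its dual is.

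\begin{dfn}
Let $Y$ be compact. A class $x\in\pi_d(W\otimes Y)$ is a \emph{scalar} if there are a compact $N$, a $W$-epi $\pi\colon N\to\Sigma^d\one$ and a map $\xi\colon N\to Y$ such that $x\circ\pi=\eta\circ\xi$. We say that $(\pi,\xi)$ \emph{presents} $x$.
\end{dfn}

A pair $(\pi,\xi)$ presents a scalar exactly when $\xi$ is $W$-null on $\fib\pi$, and this scalar is unique. We may always replace $N$ by the fiber of a $W$-null map from $N$ to a compact object; we call this \emph{shrinking} $N$. For example, let $Y'\to Y$ be a $W$-mono of compact objects. If a scalar of $Y$ comes from $W\otimes Y'$, then shrinking shows that it comes from a scalar of $Y'$.

Let $\cB$ be the monoidal $\infty$-category of $W$-bimodules in $\cC$, and let $Z=\End_\cB(W)$. Since $\cC$ is $\E_2$-monoidal, its tensor product is itself a monoidal functor $\cC\times\cC\to\cC$. Tensoring the bimodule $W$ with $\one$-bimodules therefore gives a monoidal, colimit-preserving functor $c\colon\cC\to\cB$. The underlying left module of $c(Y)$ is $W\otimes Y$. In particular, we get an $\E_2$-map $E\to Z$.

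\begin{lem}\label{lem:center}
\begin{enumerate}
\item Every scalar in $\pi_*W$ lifts to $\pi_*Z$.
\item If $f\colon\one\to\one$ is a composite of two $W$-null maps, then its image in $\pi_0Z$ is zero.
\end{enumerate}
\end{lem}
\begin{proof}
Filter $W$ by placing $D$ in filtration one. The associated graded is the tensor algebra on $\Sigma D$. For a tensor algebra, the fiber of the multiplication is the free bimodule on its weight one part. Hence there is a cofiber sequence of bimodules
\[
W\otimes\Sigma D\otimes W\to W\otimes W\to W .
\]
Applying $c(Y)\otimes_W-$ and mapping into $W$, we get a fiber sequence, natural in $Y$:
\[
\map_\cB(c(Y),W)\to\map_\cC(Y,W)\xrightarrow{\ \delta\ }\map_\cC(Y\otimes\Sigma D,W).
\]

For (1), let $(\pi,\xi)$ present $x$. The map $\eta\xi$ lifts to $c(\xi)$, so $\pi^*\delta(x)=\delta(\eta\xi)=0$. Since $\pi\otimes\Sigma D$ is $W$-epi, $\delta(x)=0$.

For (2), write $f=g\circ h$ with $h\colon\one\to X$ and $g\colon X\to\one$ both $W$-null. Since $\eta g=0$, the class $c(g)$ comes from a map $X\otimes\Sigma D\to\Sigma^{-1}W$. This map is killed by precomposition with the $W$-null map $h\otimes\Sigma D$.
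\end{proof}

\begin{prop}\label{prop:extend}
Let $(\pi,\xi)$ present a scalar $x\in\pi_dW$. If $d$ is odd or $x$ is not a unit, then $\cJ\cup\{\xi\}$ is consistent.
\end{prop}
\begin{proof}
Multiplying by a power of $u$, we may assume $d\in\{0,1\}$. Lift $x$ to $Z$, and apply Proposition \ref{prop:kill} to the $\infty$-category of left $W$-modules, with $Y=W$. We get a nonzero $W$-module $P$ for which the composite $\Sigma^dP\xrightarrow{x}W\otimes P\to P$ is null. Precomposing with $\pi\otimes P$ shows that $\xi\otimes P=0$. So $\xi$ vanishes in the endomorphism algebra of $P$ in $\cC$. This algebra is nonzero and receives an algebra map from $W$.
\end{proof}

\subsection{Maximal quotients}

\begin{prop}\label{prop:max}
If $\cJ$ is maximal, then every nonzero scalar in $\pi_*W$ is a unit of even degree, and every map $\xi\colon N\to\one$ with $N$ compact is $W$-null or $W$-epi.
\end{prop}
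\begin{proof}
In the situation of Proposition \ref{prop:extend}, maximality gives $\xi\in\cJ$. So $x\circ\pi=0$, and thus $x=0$. This proves the first statement.

For the second, we may assume that $N$ is a finite cell module, and we induct on the number of cells. Take a cofiber sequence
\[
\Sigma^{d-1}\one\xrightarrow{\alpha}N'\to N\xrightarrow{\pi}\Sigma^d\one
\]
in which $N'$ has fewer cells. If $\xi|_{N'}$ is $W$-epi, then so is $\xi$. Otherwise $\xi|_{N'}$ is $W$-null, and $\eta\xi=x\circ\pi$ for some $x\in\pi_dW$.

The inductive hypothesis also applies to the dual map $\alpha^\vee\colon N'^\vee\to\Sigma^{1-d}\one$. If $\alpha^\vee$ is $W$-epi, then $\pi$ is $W$-null, and hence so is $\xi$. If $\alpha^\vee$ is $W$-null, then $\pi$ is $W$-epi and $x$ is a scalar. So $x$ is zero or a unit, and accordingly $\xi$ is $W$-null or $W$-epi.
\end{proof}

This induction uses that $\cC$ is generated by its unit. By \cite{Ramzi}, some such hypothesis is necessary for redshift. We next enlarge $k$ until it contains all the scalars.

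\begin{prop}\label{prop:saturate}
There are an algebraically closed field $k\supset k_0$ and a consistent set $\cJ$ over $R_k$ such that:
\begin{enumerate}
\item[(i)] every map from a compact object to $\one$ is $W$-null or $W$-epi;
\item[(ii)] every scalar in $\pi_*W$ lies in the image of $\pi_*E(k)$.
\end{enumerate}
\end{prop}
\begin{proof}
Begin with a maximal $\cJ$ over $k_0$. The $u_i$ are nilpotent scalars, so they vanish in $W$. Thus at this and every later stage, $\pi_*W$ is a $k$-algebra. Base change to $k'\supset k$ replaces it by $\pi_*W\otimes_kk'$, and so preserves consistency.

Let $(\pi,\xi)$ present a scalar $x\in\pi_0W$; it is central by Lemma \ref{lem:center}. There are an algebraically closed $k'\supset k$ and $c\in k'$ such that $x-c$ is not a unit in $\pi_0W\otimes_kk'$. Indeed, if $k'=k$ does not work, then $\pi_0W$ contains the field $k(x)$. We then take $k'=\overline{k(x)}$ and $c=x$, and use that $\pi_0W\otimes_kk'$ is free over $k(x)\otimes_kk'$. By Proposition \ref{prop:extend}, we may base change to $k'$ and adjoin $\xi-[c]\pi$ to $\cJ$. After this, $x=c$.

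Do this transfinitely for all the degree zero scalars of the current $W$, taking unions at limit stages. Then enlarge $\cJ$ to a maximal set. Repeat this procedure countably many times, and take the union.

Since the $u_i$ are nilpotent in $R$, the functor $k\mapsto R_k$ preserves these unions. So at a limit stage, $W$ is the colimit of the earlier algebras and is nonzero. Moreover, compact objects, maps between them, and $W$-nullhomotopies of such maps all come from earlier stages. Now (i) and the vanishing of odd scalars follow from Proposition \ref{prop:max}, and (ii) holds by construction.
\end{proof}

\subsection{A bimodule of rank one}

Fix $k$ and $\cJ$ as in Proposition \ref{prop:saturate}. We also write $\Eb$ for the algebra $R_k\otimes_E\Eb$ in $\cC$. Its underlying object is the tensor product of the objects $\one/u_i$, so it has a cell $e_I$ of dimension $|I|$ for each $I\subset\{0,\dots,n-1\}$. Since the $u_i$ are $W$-null, each cell attachment is $W$-mono. Let $\Eb^{(s)}$ denote the $s$-skeleton.

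\begin{lem}\label{lem:socle}
Every scalar in $\pi_*(W\otimes\Eb)$ is an $E_*$-multiple of $1$.
\end{lem}
\begin{proof}
Let $x$ be a scalar, and let $s$ be minimal such that $x$ comes from $W\otimes\Eb^{(s)}$. If $s=0$, we are done by (ii). Suppose $s\geq1$. The Bocksteins $\one/u_i\to\Sigma\one\to\Sigma\one/u_i$ induce maps $\Eb\to\Sigma\Eb$. These preserve scalars, lower the skeletal filtration, and act on cells by deleting $i$ from $I$. Applying $s-1$ of them, we reduce to the case $s=1$.

So let $(\pi,\xi)$ present $x$ as a scalar of $\Eb^{(1)}$. Its coefficients on the $1$-cells are scalars and are not all zero. By (ii), after multiplying by a power of $u$, we may assume that $x$ has degree $1$ and that these coefficients are elements $c_i\in k$. After shrinking $N$, the composite $N\to\Eb^{(1)}\to\bigoplus_i\Sigma\one$ equals $([c_i])_i\circ\pi$. We obtain a map of cofiber sequences
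\[
\begin{array}{ccccccc}
N'&\longrightarrow&N&\xrightarrow{\ \pi\ }&\Sigma\one&\xrightarrow{\ \partial\ }&\Sigma N'\\
\downarrow{\scriptstyle g}&&\downarrow{\scriptstyle\xi}&&\downarrow{\scriptstyle([c_i])}&&\downarrow{\scriptstyle\Sigma g}\\
\one&\longrightarrow&\Eb^{(1)}&\longrightarrow&\bigoplus_i\Sigma\one&\xrightarrow{(u_i)}&\Sigma\one .
\end{array}
\]
The map $\partial$ is $W$-null. So is $g$, because $\xi|_{N'}$ is $W$-null and $\one\to\Eb^{(1)}$ is $W$-mono. By Lemma \ref{lem:center}(2), the class $\sum[c_i]u_i$ vanishes in $Z$. By Lemma \ref{lem:HM}, $K(n)\otimes Z=0$. This is impossible, since $W$ is a $Z$-module and $K(n)\otimes W\neq0$.
\end{proof}

\begin{lem}\label{lem:simple}
Every map $\xi\colon N\to\Eb$ of compact right $\Eb$-modules in $\cC$ is $W$-null or $W$-epi.
\end{lem}
\begin{proof}
Let $Y$ be a subcomplex of $\Eb$, and let $\xi\colon N\to Y$ be a map of compact objects of $\cC$ which is not $W$-null. We show by induction on $Y$ that the image of $\pi_*(W\otimes\xi)$ contains a nonzero scalar.

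Let $Y'\to Y\to\Sigma^s\one$ be the last cell attachment, and let $\pi\colon N\to\Sigma^s\one$ be the composite. If $\pi$ is $W$-null, we shrink $N$ so that $\xi$ lifts to $Y'$, and use induction. Otherwise, $\pi$ is $W$-epi by (i). If $\fib\pi\to Y'$ is not $W$-null, we again use induction. If it is $W$-null, then $(\pi,\xi)$ presents a scalar. This scalar has coefficient $1$ on the last cell, and it lies in the image because $W\otimes\pi$ has a section.

Now take $Y=\Eb$. By Lemma \ref{lem:socle}, the image contains $1$. Since $W\otimes\Eb$ is the free $W$-$\Eb$-bimodule on $1$, the map $W\otimes\xi$ has a section.
\end{proof}

\begin{lem}\label{lem:step}
Let $\iota\colon\Eb\to P$ and $g\colon\Sigma^d\Eb\to P$ be maps of right $\Eb$-modules in $\cC$, and suppose that $\iota$ is not $W$-null. Then there is a $c\in\pi_dE$ such that $\Eb\to P\to\cof(g-c\iota)$ is not $W$-null.
\end{lem}
\begin{proof}
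Suppose that $c=0$ does not work. By compactness, $\iota$ and $g$ lift to a compact $\Eb$-module $X$ in such a way that $\Eb\to X\to\cof(g)$ is $W$-null. As $\iota$ is not $W$-null, neither is $g$. By Lemma \ref{lem:simple} applied to its fiber, $g\colon\Sigma^d\Eb\to X$ is $W$-mono.

Let $N$ be the pullback of $g$ along $\one\to\Eb\xrightarrow{\iota}X$. The projection $N\to\one$ is $W$-epi. Because $g$ is $W$-mono, the two projections present a scalar $x\in\pi_0(W\otimes\Sigma^d\Eb)$, and $g(x)=\iota(1)\neq0$. By Lemma \ref{lem:socle}, $x=c^{-1}\cdot1$ for a unit $c\in\pi_dE$. So $g-c\iota$ is $W$-null, and $P\to\cof(g-c\iota)$ is $W$-mono.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:point}]
Start with the identity map of the right $\Eb$-module $\Eb\in\cC$, which is not $W$-null. Apply Lemma \ref{lem:step} repeatedly, as in the small object argument. The condition that $\iota$ is not $W$-null is preserved by filtered colimits. We obtain a right $\Eb$-module $P$ in $\cC$ such that $\pi_*P$ is generated over $\pi_*E$ by a single nonzero class. So $P$ is an $R_k$-$\Eb(k)$-bimodule which is free of rank one over $\Eb(k)$. The left action is an $\E_1$-map
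\[
R\to R_k\to\End_{\Eb(k)}(P)\simeq\Eb(k).\qedhere
\]
\end{proof}

\section{Redshift and iterated $K$-theory}\label{sec:redshift}

Burklund \cite{Burklund} shows that for every $n\geq1$, some generalized Moore spectrum $V=\Sph/(p^{i_0},\dots,v_{n-1}^{i_{n-1}})$ admits an $\E_3$-ring structure. We fix one. For $n=0$, we put $V=\Sph$.

\begin{proof}[Proof of Theorem \ref{thm:B}]
The $\E_3$-$E(k_0)$-algebra $R\otimes V\otimes E(k_0)$ is nonzero, by the K\"unneth formula for $K(n)$. The $u_i$ are nilpotent in it, since they are nilpotent in $\pi_0(V\otimes E(k_0))$. Apply Theorem \ref{thm:point}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Suppose $n\geq1$, and let $R'=R\otimes V\otimes\BPn^\wedge_p$. This is an $\E_3$-ring with $K(n)_*R'\neq0$. By Theorem \ref{thm:B}, it satisfies the hypotheses of Theorem \ref{thm:C}. So $L_{T(n+1)}K(R')\neq0$, and the ring map $K(R)\to K(R')$ shows that $L_{T(n+1)}K(R)\neq0$.

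For $n=0$, Theorem \ref{thm:B} gives a map $K(R)\to K(k[u^{\pm1}])$ which preserves the unit. The ring $L_{T(1)}K(k[u^{\pm1}])$ is nonzero by Theorem \ref{thm:BSY}. So its unit is nonzero, and $L_{T(1)}K(R)\neq0$.
\end{proof}

\begin{cor}\label{cor:support}
Let $R$ be a $p$-local $\E_3$-ring and let $n\geq1$. Then $L_{T(n)}K(R)=0$ if and only if $L_{T(n-1)}R=0$ and $L_{T(n)}R=0$.
\end{cor}
\begin{proof}
The ``if'' direction is Theorem \ref{thm:purity}. If $L_{T(n-1)}R\neq0$, apply Theorem \ref{thm:A}. If $L_{T(n)}R\neq0$, apply the second conclusion of Theorem \ref{thm:C} to the ring $R'$ above.
\end{proof}

Say that $R$ has \emph{height} $n$ if $n$ is the largest integer with $L_{T(n)}R\neq0$. Let $K^{(m)}$ denote the $m$-fold iterate of algebraic $K$-theory.

\begin{cor}
If $R$ is an $\E_{m+2}$-ring of height $n\geq0$, then $K^{(m)}(R)$ has height $n+m$.
\end{cor}
\begin{proof}
For $i<m$, the ring $K^{(i)}(R)$ is at least $\E_3$. At each stage, Theorem \ref{thm:A} gives the lower bound and Theorem \ref{thm:purity} gives the upper bound.
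\end{proof}

\begin{thebibliography}{BMMS}

\bibitem[AB]{AB} O.~Antol\'in-Camarena and T.~Barthel, \emph{A simple universal property of Thom ring spectra}, J. Topol. 12 (2019).

\bibitem[ABM]{ABM} C.~Ausoni, H.~\"O.~Bay{\i}nd{\i}r and T.~Moulinos, \emph{Adjunction of roots, algebraic $K$-theory and chromatic redshift}, arXiv:2211.16929.

\bibitem[AK]{AK} G.~Angelini-Knoll, \emph{Syntomic cohomology of truncated Brown--Peterson spectra}, arXiv:2602.14380.

\bibitem[AKHW]{AKHW} G.~Angelini-Knoll, J.~Hahn and D.~Wilson, \emph{Syntomic cohomology of Morava $K$-theory}, arXiv:2410.07048.

\bibitem[AMMN]{AMMN} B.~Antieau, A.~Mathew, M.~Morrow and T.~Nikolaus, \emph{On the Beilinson fiber square}, Duke Math. J. 171 (2022).

\bibitem[Ang]{Angeltveit} V.~Angeltveit, \emph{Topological Hochschild homology and cohomology of $A_\infty$ ring spectra}, Geom. Topol. 12 (2008).

\bibitem[AR]{AR} C.~Ausoni and J.~Rognes, \emph{Algebraic $K$-theory of topological $K$-theory}, Acta Math. 188 (2002).

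\bibitem[Bal]{Balmer} P.~Balmer, \emph{Nilpotence theorems via homological residue fields}, arXiv:1710.04799.

\bibitem[BGT]{BGT} A.~Blumberg, D.~Gepner and G.~Tabuada, \emph{Uniqueness of the multiplicative cyclotomic trace}, Adv. Math. 260 (2014).

\bibitem[BMMS]{BMMS} R.~Bruner, J.~P.~May, J.~McClure and M.~Steinberger, \emph{$H_\infty$ ring spectra and their applications}, Lecture Notes in Math. 1176, Springer, 1986.

\bibitem[BMS]{BMS} B.~Bhatt, M.~Morrow and P.~Scholze, \emph{Topological Hochschild homology and integral $p$-adic Hodge theory}, Publ. Math. IH\'ES 129 (2019).

\bibitem[BSY]{BSY} R.~Burklund, T.~Schlank and A.~Yuan, \emph{The chromatic Nullstellensatz}, arXiv:2207.09929.

\bibitem[Bur]{Burklund} R.~Burklund, \emph{Multiplicative structures on Moore spectra}, arXiv:2203.14787.

\bibitem[CLM]{CLM} F.~Cohen, T.~Lada and J.~P.~May, \emph{The homology of iterated loop spaces}, Lecture Notes in Math. 533, Springer, 1976.

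\bibitem[CM]{CM} S.~Chadwick and M.~Mandell, \emph{$E_n$ genera}, Geom. Topol. 19 (2015).

\bibitem[CMNN]{CMNN} D.~Clausen, A.~Mathew, N.~Naumann and J.~Noel, \emph{Descent and vanishing in chromatic algebraic $K$-theory via group actions}, arXiv:2011.08233.

\bibitem[DHS]{DHS} E.~Devinatz, M.~Hopkins and J.~Smith, \emph{Nilpotence and stable homotopy theory I}, Ann. of Math. 128 (1988).

\bibitem[HS]{HS} M.~Hopkins and J.~Smith, \emph{Nilpotence and stable homotopy theory II}, Ann. of Math. 148 (1998).

\bibitem[HW]{HW} J.~Hahn and D.~Wilson, \emph{Redshift and multiplication for truncated Brown-Peterson spectra}, Ann. of Math. 196 (2022).

\bibitem[Hys]{Hyslop} L.~Hyslop, \emph{Towards the nerves of steel conjecture}, arXiv:2410.06320.

\bibitem[Kuh]{Kuhn} N.~Kuhn, \emph{Tate cohomology and periodic localization of polynomial functors}, Invent. Math. 157 (2004).

\bibitem[LMMT]{LMMT} M.~Land, A.~Mathew, L.~Meier and G.~Tamme, \emph{Purity in chromatically localized algebraic $K$-theory}, J. Amer. Math. Soc. 37 (2024).

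\bibitem[Mat]{Mathew} A.~Mathew, \emph{Residue fields for a class of rational $\mathbf{E}_\infty$-rings and applications}, arXiv:1406.4947.

\bibitem[MNN]{MNN} A.~Mathew, N.~Naumann and J.~Noel, \emph{On a nilpotence conjecture of J.~P.~May}, arXiv:1403.2023.

\bibitem[NS]{NS} T.~Nikolaus and P.~Scholze, \emph{On topological cyclic homology}, Acta Math. 221 (2018).

\bibitem[Ram]{Ramzi} M.~Ramzi, \emph{Chromatic noshift}, arXiv:2604.01863.

\bibitem[Rav]{Ravenel} D.~Ravenel, \emph{What we still don't know about loop spaces of spheres}, Contemp. Math. 220 (1998).

\bibitem[Yam]{Yamaguchi} A.~Yamaguchi, \emph{Morava $K$-theory of double loop spaces of spheres}, Math. Z. 199 (1988).

\bibitem[Yua]{Yuan} A.~Yuan, \emph{Examples of chromatic redshift in algebraic $K$-theory}, arXiv:2111.10837.

\bibitem[Zha]{Zha} J.~Zha, \emph{Chromatic heights of homotopy fixed points of iterated topological Hochschild homology of connective spectra}, arXiv:2611.23819.

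\end{thebibliography}

\end{document}
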